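\documentclass{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\abs}[1]{\left\vert #1\right\vert}
\newcommand{\inpr}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\epi}{epi}
\DeclareMathOperator{\Prox}{Prox}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Locally Lipschitz tame functions are differences of tame convex functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Much of nonsmooth nonconvex optimization rests on one of two structural assumptions. Either the objective is a difference of convex functions (d.c.), which provides algorithms, or it is semialgebraic or, more generally, definable in an o-minimal structure, which provides convergence of the iterates.

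We prove that, for locally Lipschitz functions, the second assumption implies the first. In every dimension and every o-minimal structure on the real field, a definable function on an open convex set is d.c.\ if and only if it is locally Lipschitz, and the two convex components can be chosen definable in the same structure. Globally Lipschitz functions have globally Lipschitz components, with uniform bounds in definable families.

It follows that the distance to any nonempty definable set is d.c., and that every lower semicontinuous definable minimization problem has an exact unconstrained d.c.\ formulation. Moreover, every coercive, locally Lipschitz and definable objective has a decomposition for which the double-proximal algorithm of Banert and Bo\c{t} converges from all initial points.\vspace{1ex}

\noindent\textbf{Key Words.} d.c.\ function, d.c.\ programming, semialgebraic function, o-minimal structure, distance function, Kurdyka--\L ojasiewicz property\vspace{1ex}

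\noindent\textbf{AMS subject classification.} 26B25, 90C26, 03C64, 14P10, 49J52
\end{abstract}

\section{Introduction}

Differences of convex functions were studied by Aleksandrov \cite{Aleksandrov} and Hartman \cite{Hartman}, and they have become a standard model in nonconvex optimization through the DCA of Tao and An \cite{TaoAn}. The scope of this model depends on an old question: which functions are d.c.? Local Lipschitz continuity is necessary. It is not sufficient, and in more than one variable it can be hard to decide whether a given nonsmooth function is d.c.; see the survey \cite{BacakBorwein}.

The usual sufficient conditions start from convex functions and from functions with a locally Lipschitz gradient. They then use stability under composition \cite{Hartman} and under finite continuous selections \cite[Lemma 4.8]{VeselyZajicek}. Nouiehed, Pang and Razaviyayn \cite{NPR} established the d.c.\ property for a range of risk measures and for value functions of quadratic programs, and Ahmadi and Hall \cite{AhmadiHall} studied decompositions of polynomials into convex polynomials. Pokorn\'y and Zaj\'i\v{c}ek \cite{PZ1,PZ2} characterized the closed planar sets whose distance function is d.c.\ and obtained partial results in higher dimensions.

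The convergence theory of first-order methods is built on a different class, the \emph{tame} functions, by which we mean those definable in an o-minimal structure. These include all semialgebraic functions, and, when lower semicontinuous, they have the Kurdyka--\L ojasiewicz (K\L) property \cite{BDLS,ABS}. A Lipschitz tame function of one variable is piecewise convex or concave and therefore d.c., as noted by Kong and Lewis \cite{KongLewis} in the semialgebraic case. In several variables the Hessian can be indefinite, and its eigenvalues can blow up at different rates near the singular set. There, d.c.\ functions and Lipschitz tame functions have been treated as separate classes, see e.g.\ \cite{BFR,KongLewis}.

The two theories meet in the work of Banert and Bo\c{t} \cite{BanertBot}. Their double-proximal algorithm needs a decomposition $f=g-h$. Their convergence theorem needs the K\L{} property of an auxiliary function built from $g$ and the conjugate of $h$. To apply both to a tame objective $f$, one wants a decomposition whose \emph{components} are tame.

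In this paper, we show that such a decomposition always exists.
\begin{itemize}
\item Every Lipschitz definable function on $\RR^m$ is the difference of two convex, Lipschitz and definable functions (Theorem \ref{thm:main}).
\item A definable function on an open convex set is d.c.\ exactly when it is locally Lipschitz, and it then has definable components (Theorem \ref{thm:local}).
\item The decomposition can be chosen uniformly in definable families (Theorem \ref{thm:uniform}).
\end{itemize}
To our knowledge, these statements are new for every $m\geq2$, even for semialgebraic functions and without the requirement that the components be definable.

In Section \ref{sec:problem}, we state the main theorem together with a companion estimate for the derivative of an arbitrary bounded definable map. In Section \ref{sec:proof}, we prove both by a joint induction on the dimension. Besides the basic facts of o-minimality, the only geometric input is the decomposition of a definable set into Lipschitz cells. Section \ref{sec:extensions} treats locally Lipschitz functions and families. Section \ref{sec:application} gives the consequences for d.c.\ programming.

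\subsection{Notation and preliminaries}

We write $\norm{\cdot}$ for the Euclidean norm and the associated operator norm, $Du$ for the Jacobian of a map $u$, and $\partial_e$ for the derivative in the direction $e$. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. For any matrix $A$ with $m$ columns we set
\[
\abs{A}:=(A^{\top}A)^{1/2}\in\RR^{m\times m}.
\]
Then $\norm{\,\abs{A}v}=\norm{Av}$ for all $v$, and $\pm A\preceq\abs{A}$ if $A$ is symmetric. Since the square root is operator monotone \cite[Chapter V]{Bhatia},
\begin{equation}\label{eq:loewner}
\norm{Av}\leq\norm{Bv}\ \text{ for all }v\in\RR^m\quad\Longrightarrow\quad\abs{A}\preceq\abs{B}.
\end{equation}

We fix an o-minimal structure on the real field, and \emph{definable} refers to this structure; see \cite{vdD}. The reader may replace ``definable'' by ``semialgebraic'' throughout. A subset of $\RR^m$ is \emph{negligible} if it is definable and has empty interior. Negligible sets have measure zero, and their closures and finite unions are negligible. A property holds \emph{generically} on a set if it holds there outside a negligible set. We use the following standard facts \cite[Chapters 3, 4, 6 and 7]{vdD}.
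\begin{enumerate}
\item \emph{Cell decomposition.} For every $r\geq1$, a definable set is a finite union of $C^r$ cells, and a definable map is generically of class $C^r$. A $C^r$ cell is a connected $C^r$ manifold which is definably homeomorphic to an open subset of some $\RR^l$. An open cell meets each line parallel to the last axis in a possibly empty interval. The generic fibres of a negligible subset of a product space are negligible.
\item \emph{Definable choice.} A definable family of nonempty sets has a definable selection.
\item \emph{Uniform monotonicity.} A definable function on an interval is $C^1$ and monotone between finitely many break points. In a definable family, the number of break points can be bounded uniformly.
\end{enumerate}
A definable $L$-Lipschitz function $f$ on a nonempty set $E\subseteq\RR^m$ has the definable $L$-Lipschitz extension $x\mapsto\inf_{z\in E}(f(z)+L\norm{x-z})$ to $\RR^m$.

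A \emph{Lipschitz cell} is a set of the form
\begin{equation}\label{eq:cell}
C=\{x\in\RR^m\mid \alpha_j(x_1,\dots,x_{j-1})<x_j<\beta_j(x_1,\dots,x_{j-1}),\ j=1,\dots,m\},
\end{equation}
where $\alpha_j\leq\beta_j$ are definable Lipschitz functions on $\RR^{j-1}$, and $\alpha_j\equiv-\infty$ and $\beta_j\equiv+\infty$ are also allowed. The next result is due to Paw\l ucki \cite{Pawlucki}, following Kurdyka \cite{Kurdyka}.

\begin{lemma}\label{lem:cells}
Every open definable subset of $\RR^m$ is the union of a negligible set and finitely many sets $C$ with the following properties: $C$ is a Lipschitz cell after a permutation of the coordinates, and every definable $C^1$ function on $C$ with bounded gradient is Lipschitz.
\end{lemma}

In \cite{Pawlucki}, the functions $\alpha_j<\beta_j$ are defined only on the corresponding projection of $C$. The form \eqref{eq:cell} is obtained by extending them as above and replacing $\beta_j$ by $\max\{\alpha_j,\beta_j\}$.

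Finally, we fix a finite set $\Ee$ of unit vectors of $\RR^m$ such that every unit vector is within distance $1/5$ of $\Ee$. For all unit vectors $a,b$ and all symmetric matrices $H$,
\begin{align}
&\text{some } e\in\Ee\text{ satisfies }\inpr{e}{a}\geq\tfrac12\text{ and }\abs{\inpr{e}{b}}\geq\tfrac12,\label{eq:net1}\\
&\text{some } e\in\Ee\text{ satisfies }\abs{\inpr{He}{e}}\geq\tfrac12\norm{H}.\label{eq:net2}
\end{align}
For \eqref{eq:net1}, change the sign of $b$ so that $\inpr{a}{b}\geq0$, approximate the bisector of $a$ and $b$, and use $1/\sqrt2-1/5>1/2$. For \eqref{eq:net2}, approximate an eigenvector for an eigenvalue of largest modulus.

\section{Problem statement}\label{sec:problem}

Let $\Kk_m$ be the set of all convex, Lipschitz and definable functions $\RR^m\to\RR$. It is closed under sums, maxima and multiplication by nonnegative numbers. Given a Lipschitz definable function $f$, we look for $h\in\Kk_m$ such that $f+h$ is convex. Such an $h$ must satisfy $-\nabla^2f\preceq\nabla^2h$ generically, which suggests the following notion.

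\begin{definition}
Let $Q$ be a definable map from a set $U\subseteq\RR^m$ to the symmetric $m\times m$ matrices, defined at least generically on $U$. We say that $Q$ is \emph{dominated} on $U$ if there is $g\in\Kk_m$ such that $Q\preceq\nabla^2g$ generically on $U$.
\end{definition}

\begin{remark}\label{rem:pieces}
Sums and nonnegative multiples of dominated maps are dominated, and the notion is invariant under orthogonal changes of coordinates. Hessians of convex functions are positive semidefinite, so a map which is dominated on each of finitely many sets is dominated on their union. When proving domination, we may therefore split $U$ into finitely many definable pieces, discard negligible sets, and assume that the pieces are open.
\end{remark}

\begin{theorem}\label{thm:main}
The following statements hold for every $m\geq0$.
\begin{description}
\item[$(\mathrm A_m)$] For every $k$ and every bounded definable map $u:\RR^m\to\RR^k$, the map $\abs{Du}$ is dominated on $\RR^m$.
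\item[$(\mathrm B_m)$] Every Lipschitz definable function $f:\RR^m\to\RR$ can be written as $f=g-h$ with $g,h\in\Kk_m$.
\end{description}
\end{theorem}

No continuity is assumed in $(\mathrm A_m)$. This matters, because the induction applies it to maps produced by definable choice.

\begin{remark}
For every nonempty definable set $S\subseteq\RR^m$, the function $\dist(\cdot,S)$ is Lipschitz and definable. By $(\mathrm B_m)$, it is d.c. For an arbitrary nonempty closed set, the squared distance is d.c., but the distance itself need not be \cite{BacakBorwein,PZ1}.
\end{remark}

\section{The decomposition}\label{sec:proof}

The induction step has three ingredients. First, kinks lie on hypersurfaces, and $(\mathrm B_{m-1})$ allows us to correct them. Second, one step of Gaussian elimination splits $Du$ into a matrix of rank one and a remainder which is controlled by $(\mathrm A_{m-1})$. Third, to control the part of rank one, it is enough to find a function with bounded gradient whose Hessian is at least as large as $Du$ in norm, up to a constant. We give four explicit candidates, one of which works at each generic point.

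Throughout Sections \ref{sec:kinks}--\ref{sec:large}, $m\geq1$.

\subsection{Correction of kinks}\label{sec:kinks}

The correction by a maximum of two convex functions in the next proof is also used in \cite[Section 3]{PZ1}.

\begin{lemma}\label{lem:kinks}
Assume $(\mathrm B_{m-1})$. Let $f:\RR^m\to\RR$ be Lipschitz and definable, and let $-\nabla^2f$ be dominated on $\RR^m$. Then there is $h\in\Kk_m$ with $f+h\in\Kk_m$.
\end{lemma}

\begin{proof}
After adding an element of $\Kk_m$ to $f$, we may assume that $f$ is $C^2$ with $\nabla^2f\succeq0$ outside a closed negligible set $Z$. Let $L$ be a Lipschitz constant of $f$.

Apply Lemma \ref{lem:cells} to $\RR^m\setminus Z$. The closures of the resulting cells cover $\RR^m$, so $Z$ lies in the union of their boundaries. By \eqref{eq:cell}, $Z$ is covered by finitely many sets
\[
\Gamma=\{x\in\RR^m\mid x_j=\theta(x)\},
\]
where $\theta$ is Lipschitz, definable and independent of $x_j$, and $j$ depends on $\Gamma$.

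Fix one such $\Gamma$. Put $y(x):=x_j-\theta(x)$, and let $\pi(x)$ be the point obtained from $x$ by replacing $x_j$ with $\theta(x)$. The functions $\theta$ and $f\circ\pi$ are Lipschitz definable functions of $m-1$ variables. By $(\mathrm B_{m-1})$, there are $a,b,c\in\Kk_m$ such that $y=a-b$ and $f\circ\pi+c$ is convex. Set
\[
h_\Gamma:=2L\max\{a,b\}+c=L\abs{y}+L(a+b)+c\in\Kk_m.
\]
Since $\norm{x-\pi(x)}=\abs{y(x)}$, we have
\[
f+h_\Gamma\geq(f\circ\pi+c)+L(a+b),
\]
with equality on $\Gamma$. The right-hand side is convex. Hence, at each point of $\Gamma$, the function $f+h_\Gamma$ is touched from below by an affine function.

Let $h$ be the sum of the functions $h_\Gamma$. At every point of $\RR^m$, the function $f+h$ is touched from below, locally, by an affine function. On $Z$ this follows from the previous paragraph and the convexity of the other summands. Outside $Z$, the function $f+h$ is locally convex.

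Suppose that $f+h$ is not convex. Restricting it to a segment and subtracting an affine function, we obtain a continuous $\phi:[0,1]\to\RR$ with $\phi(0)=\phi(1)=0<\max\phi$. Let $t_0\in(0,1)$ be the smallest maximizer. An affine function which touches $\phi$ locally from below at $t_0$ has a local maximum there, so it is constant. Thus $\phi=\phi(t_0)$ near $t_0$, contrary to the choice of $t_0$.
\end{proof}

\begin{lemma}\label{lem:twosided}
Assume $(\mathrm B_{m-1})$. Let $G$ be a definable $C^2$ function with bounded gradient on an open set $U\subseteq\RR^m$. If $-\nabla^2G$ is dominated on $U$, then so is $\nabla^2G$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cells} and Remark \ref{rem:pieces}, we may assume that $U$ has the form \eqref{eq:cell} and that $G$ is Lipschitz. Extend $G$ to a Lipschitz definable function on $\RR^m$. Define $r=(r_1,\dots,r_m):\RR^m\to\RR^m$ recursively by
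\[
r_j(x):=\min\bigl\{\max\{x_j,\alpha_j(r_1(x),\dots,r_{j-1}(x))\},\ \beta_j(r_1(x),\dots,r_{j-1}(x))\bigr\}.
\]
This map is Lipschitz and definable, and it is the identity on $U$. Put $f:=G\circ r$. Then $-\nabla^2f$ is dominated on $U$.

For $x\notin U$, let $j$ be the first index at which an inequality in \eqref{eq:cell} fails, and let $\omega\in\{\alpha_j,\beta_j\}$ be a bound that is violated. Then
\[
f(x)=f\bigl(x_1,\dots,x_{j-1},\omega(x_1,\dots,x_{j-1}),x_{j+1},\dots,x_m\bigr).
\]
Thus $\RR^m\setminus U$ is covered by at most $2m$ definable sets, on each of which $f$ agrees with a Lipschitz definable function of $m-1$ variables. By $(\mathrm B_{m-1})$, $-\nabla^2f$ is dominated on each of them, and hence on $\RR^m$.

Lemma \ref{lem:kinks} gives $h\in\Kk_m$ with $f+h\in\Kk_m$. Generically on $U$ we have $\nabla^2G\preceq\nabla^2(f+h)$.
\end{proof}

\subsection{Elimination of one variable}

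The next lemma bounds the derivatives of a whole family of maps by the derivative of a single map. It does not use the induction hypothesis. The determinant argument in its proof is the classical one for Auerbach bases, known in this form as a barycentric spanner \cite{AwerbuchKleinberg}.

\begin{lemma}\label{lem:parameters}
Let $\Omega\subseteq\RR^n\times\RR^l$ be open, and let $w:\Omega\to\RR^k$ be definable and $C^1$. Suppose that $p$, $w(z,p)$ and $D_pw(z,p)$ are bounded for $(z,p)\in\Omega$. Then there are a bounded definable map $W:\RR^n\to\RR^N$, for some $N$, and a closed negligible set $Z\subseteq\RR^n$ such that $W$ is $C^1$ outside $Z$ and
\[
\norm{D_zw(z,p)v}\leq\norm{DW(z)v}\qquad\text{for all }(z,p)\in\Omega\text{ with }z\notin Z\text{ and all }v\in\RR^n.
\]
\end{lemma}

\begin{proof}
The case $n=0$ is trivial, so let $n\geq1$. Write $A:=D_zw$ and $c:=1+\sup_\Omega\norm{D_pw}$. For a definable map $\sigma$ from a subset of $\RR^n$ to $\RR^l$ with graph in $\Omega$, put
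\[
V_\sigma(z):=\bigl(\sigma(z),w(z,\sigma(z))\bigr).
\]
These maps are bounded by a constant independent of $\sigma$. By the chain rule,
\[
A(z,\sigma(z))=D\bigl[w(\cdot,\sigma(\cdot))\bigr](z)-D_pw(z,\sigma(z))D\sigma(z).
\]
Hence, generically on the domain of $\sigma$,
\begin{equation}\label{eq:selection}
\norm{A(z,\sigma(z))v}\leq c\norm{DV_\sigma(z)v}\qquad\text{for all }v\in\RR^n.
\end{equation}

Let $\mathcal A_z:=\{A(z,p)\mid(z,p)\in\Omega\}$. We claim that $\mathcal A_z$ is bounded for generic $z$. Otherwise it is unbounded for all $z$ in some bounded open cube $I$. Definable choice then gives a definable family $(\sigma_s)_{s>0}$ of maps on $I$ with $\norm{A(z,\sigma_s(z))}\geq s$. By \eqref{eq:selection},
\[
\int_I\norm{DV_{\sigma_s}(z)}\,\mathrm dz\geq\frac{s}{c}\operatorname{vol}(I).
\]
On the other hand, the components of $V_{\sigma_s}$ are uniformly bounded. By uniform monotonicity, they have a uniformly bounded number of intervals of monotonicity on the segments of $I$ parallel to the axes. Integrating each partial derivative along such segments and using Fubini's theorem, we see that the integral is bounded independently of $s$. This contradiction proves the claim.

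Let $E$ be the definable set of all $z$ for which $\mathcal A_z$ is nonempty and bounded, and let $\nu:=kn$. For $z\in E$ there are $\nu$ elements of $\mathcal A_z$, with repetitions allowed, such that each element of $\mathcal A_z$ is a linear combination of them with coefficients in $[-2,2]$. This is clear if $\mathcal A_z=\{0\}$. Otherwise, fix a determinant on the linear span of $\mathcal A_z$. Among the bases of this span contained in $\mathcal A_z$, choose one whose determinant has modulus at least half the supremum, and apply Cramer's rule.

By definable choice, these elements can be taken to be $A(z,\sigma^1(z)),\dots,A(z,\sigma^\nu(z))$ with definable maps $\sigma^i$ on $E$. For generic $z\in E$, all $p$ with $(z,p)\in\Omega$ and all $v$, inequality \eqref{eq:selection} gives
\[
\norm{A(z,p)v}\leq2c\sum_{i=1}^\nu\norm{DV_{\sigma^i}(z)v}.
\]
The assertion follows with $W:=2c\nu\,(V_{\sigma^1},\dots,V_{\sigma^\nu})$ on $E$ and $W:=0$ elsewhere.
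\end{proof}

\begin{lemma}\label{lem:pivot}
Assume $(\mathrm A_{m-1})$. Let $U\subseteq\RR^m$ be open, and let $u:U\to\RR^k$ and $p:U\to\RR$ be bounded, definable and $C^1$. Let $e$ be a unit vector such that $\partial_ep>0$ on $U$ and $b:=\partial_eu/\partial_ep$ is bounded. Put
\[
R:=Du-b\,\nabla p^{\top}.
\]
Then $Re=0$, and $\abs{R}$ is dominated on $U$.
\end{lemma}

\begin{proof}
The identity $Re=0$ is immediate. By Remark \ref{rem:pieces}, we may assume that $e$ is the last coordinate vector, and then that $U$ is an open cell. Let $\pi:\RR^m\to\RR^{m-1}$ drop the last coordinate. The map $\Psi(x):=(\pi x,p(x))$ is a local diffeomorphism. It is injective, because $p$ increases strictly on the intervals in which $U$ meets the lines parallel to $e$. Thus $\Omega:=\Psi(U)$ is open, and $w:=u\circ\Psi^{-1}$ is definable and $C^1$.

Differentiating $u(x)=w(\pi x,p(x))$ yields
\[
D_pw(\Psi(x))=b(x)\qquad\text{and}\qquad R(x)=D_zw(\Psi(x))\,\pi.
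\]
Lemma \ref{lem:parameters} therefore gives a bounded definable map $W$ on $\RR^{m-1}$ such that, generically on $U$, $\norm{R(x)v}\leq\norm{DW(\pi x)\pi v}$ for all $v$. By $(\mathrm A_{m-1})$, there is $g\in\Kk_{m-1}$ with $\abs{DW}\preceq\nabla^2g$ generically. Since $\pi\pi^\top$ is the identity, \eqref{eq:loewner} shows that, generically on $U$,
\[
\abs{R(x)}\preceq\abs{DW(\pi x)\pi}=\pi^\top\abs{DW(\pi x)}\pi\preceq\nabla^2(g\circ\pi)(x).
\]
As $g\circ\pi\in\Kk_m$, this proves the lemma.
\end{proof}

\subsection{Functions with a large Hessian}\label{sec:large}

In one variable, a primitive $G$ of a bounded function $u$ has bounded derivative and satisfies $G''=u'$. But primitives of definable functions need not be definable. The next lemma is a definable substitute for integration, valid in every dimension. Its starting point \eqref{eq:gradient} is a well-known estimate; compare \cite{KurdykaPawlucki}.

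\begin{lemma}\label{lem:large}
Let $u:\RR^m\to\RR$ be bounded and definable. Up to a negligible set, the set where $\nabla u$ exists and is nonzero is covered by finitely many open definable sets $U$ with the following property: there are a definable $C^2$ function $G$ on $U$ with bounded gradient and a constant $c$ such that
\[
0<\norm{\nabla u}\leq c\norm{\nabla^2G}\qquad\text{on }U.
\]
\end{lemma}

\begin{proof}
We may assume $\abs{u}\leq1$. Choose a nonempty closed negligible set $Z$ such that $u$ is $C^3$ outside $Z$ and each $\partial^2u/\partial x_i^2$ has constant sign (possibly zero) on each connected component of $\RR^m\setminus Z$. Let $d:=\dist(\cdot,Z)$. For $x\notin Z$, the function $u$ is convex or concave on the open segment of half-length $d(x)$ centred at $x$ and parallel to the $i$th axis. Comparison with the tangent at $x$ gives $d(x)\abs{\partial u(x)/\partial x_i}\leq2$. Hence
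\begin{equation}\label{eq:gradient}
d\norm{\nabla u}\leq\Lambda:=2\sqrt m\qquad\text{on }\RR^m\setminus Z.
\end{equation}

Generically, $d$ is $C^2$ and $\norm{\nabla d}=1$. By \eqref{eq:net1}, it is enough to work on an open definable subset of $\RR^m\setminus Z$ on which this holds and on which, for a fixed $e\in\Ee$,
\[
w:=u'\geq\tfrac12\norm{\nabla u}>0\qquad\text{and}\qquad\abs{d'}\geq\tfrac12.
\]
Here and in the rest of the proof, a prime denotes $\partial_e$. Note that $dw\leq\Lambda$. Consider the four definable $C^2$ functions
\[
G_0:=d,\qquad G_1:=d\,u,\qquad G_2:=d^2w,\qquad G_3:=\sqrt{G_0G_2},
\]
and put $\varepsilon:=1/(64\Lambda)$. We show that at each point there is an index $i$ with
\begin{equation}\label{eq:goal}
\norm{\nabla G_i}=O(1)\qquad\text{and}\qquad\norm{\nabla^2G_i}\geq\varepsilon w,
\end{equation}
where the constants implied by $O(\cdot)$ depend only on $m$. The lemma then follows by taking the interiors of the four definable sets on which \eqref{eq:goal} holds.

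The gradients of $G_0$ and $G_1$ are bounded by $1$ and $1+\Lambda$, respectively. So \eqref{eq:goal} holds for $i=0$ or $i=1$ unless
\begin{equation}\label{eq:small}
\norm{\nabla^2d}<\varepsilon w\qquad\text{and}\qquad\norm{\nabla^2G_1}<\varepsilon w.
\end{equation}
Consider a point at which \eqref{eq:small} holds. From
\[
\nabla^2G_1=u\nabla^2d+\nabla d\,\nabla u^\top+\nabla u\,\nabla d^\top+d\,\nabla^2u
\]
we obtain $d\norm{\nabla^2u}=O(w)$ and $\abs{2d'w+dw'}\leq2\varepsilon w$. Since $\nabla G_2=2dw\nabla d+d^2(\nabla^2u)e$, it follows that
\begin{equation}\label{eq:G2}
\norm{\nabla G_2}=O(dw)\qquad\text{and}\qquad\abs{G_2'}\leq2\varepsilon dw.
\end{equation}
In particular $\norm{\nabla G_2}=O(1)$. So \eqref{eq:goal} holds for $i=2$ unless $\norm{\nabla^2G_2}<\varepsilon w$, which we now assume as well.

By \eqref{eq:G2}, the gradient
\[
\nabla G_3=\tfrac12(dw)^{1/2}\nabla d+\tfrac12(dw)^{-1/2}\nabla G_2
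\]
has norm $O((dw)^{1/2})=O(1)$. Differentiating $\log G_3$ twice gives
\[
\frac{G_3''}{G_3}=\frac{G_0''}{2G_0}+\frac{G_2''}{2G_2}-\frac14\left(\frac{G_0'}{G_0}-\frac{G_2'}{G_2}\right)^2.
\]
After multiplication by $d^2$, our estimates yield
\[
\frac{d^2G_3''}{G_3}=\frac{d\,d''}{2}+\frac{G_2''}{2w}-\frac14\left(d'-\frac{G_2'}{dw}\right)^2
\leq\frac{\varepsilon\Lambda}{2}+\frac{\varepsilon}{2}-\frac14\left(\frac12-2\varepsilon\right)^2\leq-\frac1{32}.
\]
Therefore
\[
\norm{\nabla^2G_3}\geq\frac{G_3}{32d^2}=\frac{w}{32\sqrt{dw}}\geq\frac{w}{32\sqrt\Lambda}\geq\varepsilon w,
\]
and \eqref{eq:goal} holds for $i=3$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both statements are trivial for $m=0$. Let $m\geq1$, and assume $(\mathrm A_{m-1})$ and $(\mathrm B_{m-1})$.

To prove $(\mathrm A_m)$, let $u:\RR^m\to\RR^k$ be bounded and definable. There is nothing to prove on the set where $Du=0$. We split the rest according to which component of $u$ has the largest gradient, and apply Lemma \ref{lem:large} to that component. We split further by means of \eqref{eq:net2}, and replace $G$ by $-G$ where necessary. By Remark \ref{rem:pieces}, it then suffices to dominate $\abs{Du}$ on an open definable set $U$ of the following kind. The map $u$ is $C^1$ on $U$, and there are a definable $C^2$ function $G$ with bounded gradient, a constant $c$ and a fixed unit vector $e$ such that $H:=\nabla^2G$ satisfies
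\[
\norm{Du}\leq c\norm{H}\qquad\text{and}\qquad\lambda:=\inpr{He}{e}\geq\tfrac12\norm{H}>0\qquad\text{on }U.
\]
Put
\[
p:=\partial_eG,\qquad\zeta:=\nabla p=He,\qquad P:=\frac{\zeta\zeta^\top}{\lambda}\succeq0.
\]
The function $p$ is bounded, $\partial_ep=\lambda>0$, $\norm{\zeta}\leq2\lambda$ and $Pe=\zeta$.

We first apply Lemma \ref{lem:pivot} to the bounded map $\nabla G$ and the function $p$. The quotient in that lemma is $\zeta/\lambda$, which is bounded, and the remainder is $H-P$. Hence $\abs{H-P}$ is dominated on $U$. Since
\[
-H\preceq P-H\preceq\abs{H-P},
\]
so is $-H$. By Lemma \ref{lem:twosided}, $H$ is dominated on $U$. Since $P\preceq H+\abs{H-P}$, it follows that $P$ is dominated on $U$.

Next we apply Lemma \ref{lem:pivot} to $u$ and the same function $p$. The quotient $b=\partial_eu/\lambda$ satisfies $\norm{b}\leq2c$. Thus
\[
Du=R+b\,\zeta^\top,\qquad Re=0,
\]
and $\abs{R}$ is dominated on $U$. Consequently, the positive semidefinite map $S:=\abs{R}+P$ is dominated on $U$.

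It remains to compare $\abs{Du}$ with $S$. Since $\abs{R}e=0$, we have $Se=\zeta$. For every $v\in\RR^m$ this gives
\begin{align*}
\abs{\inpr{\zeta}{v}}&=\abs{\inpr{e}{Sv}}\leq\norm{Sv},\\
\norm{Rv}&=\norm{Sv-Pv}\leq\norm{Sv}+2\abs{\inpr{\zeta}{v}}\leq3\norm{Sv}.
\end{align*}
Hence $\norm{(Du)v}\leq(3+2c)\norm{Sv}$, and \eqref{eq:loewner} yields $\abs{Du}\preceq(3+2c)S$. This proves $(\mathrm A_m)$.

To prove $(\mathrm B_m)$, let $f$ be Lipschitz and definable. Let $u:=\nabla f$ where the gradient exists, and $u:=0$ elsewhere. This map is bounded and definable, and generically $-\nabla^2f\preceq\abs{Du}$. By $(\mathrm A_m)$ and Lemma \ref{lem:kinks}, there is $h\in\Kk_m$ with $g:=f+h\in\Kk_m$.
\end{proof}

\section{Local and uniform versions}\label{sec:extensions}

\subsection{The case when $f$ is locally Lipschitz}

Hartman \cite{Hartman} showed that a locally d.c.\ function on an open convex set is d.c. Patching along an infinite exhaustion does not preserve definability, so we divide by a convex weight instead.

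\begin{theorem}\label{thm:local}
Let $\Omega\subseteq\RR^m$ be nonempty, open and convex, and let $f:\Omega\to\RR$ be definable. The following statements are equivalent:
\begin{enumerate}
\item $f$ is locally Lipschitz;
\item $f$ is the difference of two convex functions $\Omega\to\RR$;
\item $f$ is the difference of two definable convex functions $\Omega\to\RR$.
\end{enumerate}
\end{theorem}

\begin{proof}
Finite convex functions on $\Omega$ are locally Lipschitz, so we only have to show that the first statement implies the third. Let
\[
\psi(x):=\norm{x}+\frac1{\dist(x,\RR^m\setminus\Omega)},
\]
where the second term is omitted if $\Omega=\RR^m$. The distance to the complement is positive and concave on $\Omega$. Hence $\psi$ is convex and definable, and it has compact sublevel sets.

Let $M(t)$ be the least number $\geq1$ which bounds $\norm{\nabla f}+\abs{f}\norm{\nabla\psi}$ at all points of $\{\psi\leq t\}$ where both gradients exist. The function $M$ is finite, nondecreasing and definable. The definable function $\eta(t):=M(t)+t^2$ is eventually $C^2$ and eventually convex or concave. As it grows superlinearly, it is eventually convex. The derivative of the bounded definable function $1/\eta$ has a limit at $+\infty$, which must be zero. Choose $t_0>0$ such that $\eta$ is $C^2$, convex and increasing on $[t_0,+\infty)$, with $\eta'\leq\eta^2$ there. Set
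\[
\tau:=\max\{\psi,t_0\},\qquad q:=\eta(\tau)^2.
\]
Then $q\geq1$ is convex and definable on $\Omega$. The function $f/q$ is locally Lipschitz, and almost everywhere
\[
\norm{\nabla(f/q)}\leq\frac{\norm{\nabla f}}{\eta(\tau)^2}+\frac{2\eta'(\tau)\abs{f}\norm{\nabla\psi}}{\eta(\tau)^3}
\leq\frac{M(\tau)}{\eta(\tau)^2}+\frac{2M(\tau)}{\eta(\tau)}\leq3.
\]
Since $\Omega$ is convex, $f/q$ is Lipschitz. We extend it to $\RR^m$ and apply Theorem \ref{thm:main} to obtain $f/q=a-b$ on $\Omega$ with $a,b\in\Kk_m$. Adding a multiple of $1+\norm{\cdot}$ to both, we may assume $a,b\geq0$. Then
\[
f=\tfrac12\bigl((q+a)^2+b^2\bigr)-\tfrac12\bigl((q+b)^2+a^2\bigr).
\]
Squares of nonnegative convex functions are convex, so this is the required decomposition.
\end{proof}

\subsection{Uniform bounds}

\begin{theorem}\label{thm:uniform}
Let $T\subseteq\RR^l$, and let $f:\RR^m\times T\to\RR$ be a definable function such that $f_t:=f(\cdot,t)$ is $1$-Lipschitz for every $t\in T$. Then there are a constant $M$ and a definable function $h:\RR^m\times T\to\RR$ such that, for every $t\in T$, the function $h_t:=h(\cdot,t)$ is convex and $M$-Lipschitz and $f_t+h_t$ is convex.
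\end{theorem}

\begin{proof}
Suppose first that $f_t(x)=0$ whenever $\norm{x}\geq2$, so that $\abs{f}\leq2$. We use induction on $\dim T$. For finite $T$, Theorem \ref{thm:main} applies. The assertion is preserved under finite unions and definable reparametrizations of $T$. By cell decomposition, we may thus assume that $T$ is open in $\RR^l$, and by the induction hypothesis we may remove closed negligible sets from $T$.

The function $(t,x)\mapsto f(x,t)$ is $C^1$ on an open definable subset $\Omega$ of $T\times\{\norm{x}<3\}$ with negligible complement. After removing a closed negligible set from $T$, we may assume that the fibre of $\Omega$ over each $t\in T$ is dense in this ball. As the functions $f_t$ are $1$-Lipschitz, $f$ is then jointly continuous. Next we apply Lemma \ref{lem:parameters}, with $t$ in the role of $z$ and $x$ in the role of $p$. After a further removal, there is a continuous definable function $\kappa\geq0$ on $T$ such that $\norm{\nabla_tf(x,t)}\leq\kappa(t)$ generically on $\RR^m\times T$.

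Let $r:=1/(1+\kappa)$ on $T$ and $r:=0$ elsewhere, and put
\[
\rho(t):=\inf_{s\in\RR^l}\bigl(r(s)+\norm{s-t}\bigr).
\]
This function is definable and $1$-Lipschitz, satisfies $0\leq\rho\leq r$, and is positive exactly on $T$. Define
\[
F(x,t):=\rho(t)\,f\bigl(x/\rho(t),t\bigr)\quad\text{for }t\in T,\qquad F(x,t):=0\quad\text{for }t\notin T.
\]
Since $\abs{F}\leq2\rho$, the function $F$ is continuous on $\RR^{m+l}$. Generically on $\RR^m\times T$, with $\xi:=x/\rho(t)$,
\[
\nabla_xF=\nabla_xf(\xi,t),\qquad
\nabla_tF=\bigl(f(\xi,t)-\inpr{\nabla_xf(\xi,t)}{\xi}\bigr)\nabla\rho(t)+\rho(t)\nabla_tf(\xi,t).
\]
These vectors have norm at most $1$ and $5$, respectively. Almost every line parallel to a given axis meets a given negligible set in finitely many points. A continuous definable function with generically bounded gradient is therefore Lipschitz.

By Theorem \ref{thm:main}, there is $H\in\Kk_{m+l}$ such that $F+H$ is convex. The functions $h_t(x):=H(\rho(t)x,t)/\rho(t)$ have the required properties, with $M$ a Lipschitz constant of $H$.

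In the general case we may assume $f_t(0)=0$. Let $\chi(x):=\min\{1,\max\{0,2-\norm{x}\}\}$, and apply the first part to the family of $1$-Lipschitz functions
\[
x\mapsto\frac{\chi(x)f_t(sx)}{3s},\qquad(t,s)\in T\times(0,+\infty).
\]
After rescaling and subtracting constants, we obtain a definable family of convex functions $h_{t,s}$ with a common Lipschitz constant, such that $h_{t,s}(0)=0$ and $f_t+h_{t,s}$ is convex on $\{\norm{x}\leq s\}$. For fixed $x$ and $t$, the function $s\mapsto h_{t,s}(x)$ is bounded and definable, so it has a limit $h_t(x)$ as $s\to+\infty$. The limit is definable in $(x,t)$ and has the required properties.
\end{proof}

\begin{remark}
The $1$-Lipschitz functions on $\RR^m$ whose graphs are described by sign conditions on at most $D$ polynomials of degree at most $D$ form a semialgebraic family. Hence, after scaling, every $L$-Lipschitz function with such a description has convex semialgebraic components with Lipschitz constant at most $M(m,D)L$. The number and the degrees of the polynomials describing the components are also bounded in terms of $m$ and $D$. Zigzag functions on the line show that $M(m,D)$ must grow with $D$.
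\end{remark}

\section{Application to d.c.\ programming}\label{sec:application}

Let $f=g-h$ with convex functions $g,h:\RR^m\to\RR$. Write $h^*$ for the conjugate of $h$, $\partial$ for the convex subdifferential, and $\Prox_{\gamma g}(x)$ for the minimizer of $\gamma g+\frac12\norm{\cdot-x}^2$. With no smooth term and with the identity as linear operator, the algorithm of \cite{BanertBot} reads
\begin{equation}\label{eq:algorithm}
x_{n+1}=\Prox_{\gamma_ng}(x_n+\gamma_ny_n),\qquad y_{n+1}=\Prox_{\mu_nh^*}(y_n+\mu_nx_{n+1}).
\end{equation}
We assume that the stepsizes $\gamma_n$ and $\mu_n$ lie in a compact subset of $(0,+\infty)$. The analysis in \cite{BanertBot} uses the function
\[
\Phi(x,y):=g(x)+h^*(y)-\inpr{x}{y}.
\]
We have $\Phi(x,y)\geq f(x)$, with equality if $y\in\partial h(x)$. A pair $(x,y)$ is \emph{critical} if $y\in\partial g(x)\cap\partial h(x)$. A point $x$ is \emph{d-stationary} if $f'(x;v)\geq0$ for all $v$, or equivalently if $\partial h(x)\subseteq\partial g(x)$. Criticality depends on the decomposition, whereas d-stationarity does not.

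We use the following results of \cite[Propositions 2 and 5, Theorem 1 and Lemma 4]{BanertBot}, numbered as in the arXiv version of October 2016. The rate estimate goes back to \cite{AttouchBolte}.
\begin{itemize}
\item The values $\Phi(x_n,y_n)$ do not increase. A finite value decreases strictly in the next step unless $(x_n,y_n)$ is critical.
\item If $\Phi$ is a K\L{} function which is bounded below and the iterates are bounded, then they have finite length and converge to a critical pair.
\item If, in addition, the desingularizing function in the K\L{} inequality is a multiple of a power, then the distance to the limit is $O(n^{-\kappa})$ for some $\kappa>0$.
\end{itemize}
Proper, lower semicontinuous and definable functions are K\L{} functions, and in the semialgebraic case the desingularizing function can be taken of this form \cite{BDLS,ABS}.

\begin{remark}
Tameness of $f$ does not give the K\L{} property of $\Phi$ for an arbitrary decomposition. Take $f(x)=x^2$ on $\RR$, $h(x)=\sum_{j\geq1}2^{1-j}\max\{x-2^{-j},0\}$ and $g=f+h$. The pairs $(2^{-j},2^{2-j})$ are critical and converge to $(0,0)$, and their values $4^{-j}$ decrease to $\Phi(0,0)=0$. So the K\L{} inequality fails at $(0,0)$. The definability of the components in Theorem \ref{thm:local} is what excludes this behaviour.
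\end{remark}

\subsection{Convergence of the double-proximal algorithm}

We call a function \emph{coercive} if its sublevel sets are bounded.

\begin{theorem}\label{thm:algorithm}
Let $f:\RR^m\to\RR$ be locally Lipschitz, definable and coercive. Then there are definable convex functions $g,h:\RR^m\to\RR$ with $f=g-h$, a number $\delta>0$ and an integer $N$ such that the following statements hold.
\begin{enumerate}
\item For every initial pair $(x_0,y_0)$, the sequence \eqref{eq:algorithm} has finite length and converges to a critical pair $(\bar x,\bar y)$. If $f$ is semialgebraic, then $\norm{x_n-\bar x}=O(n^{-\kappa})$ for some $\kappa>0$.
\item If $f(x_0)<\min f+\delta$ and $y_0\in\partial h(x_0)$, then $\bar x$ is a global minimizer of $f$.
\item Whenever the limit $\bar x$ is not d-stationary, restart \eqref{eq:algorithm} from $(\bar x,y)$ with any $y\in\partial h(\bar x)\setminus\partial g(\bar x)$. Then a d-stationary point of $f$ is reached after at most $N$ runs.
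\end{enumerate}
\end{theorem}

\begin{proof}
Take $g$ and $h$ from Theorem \ref{thm:local}, applied in the semialgebraic structure if $f$ is semialgebraic. Then $\Phi$ is proper, lower semicontinuous, definable in the same structure and bounded below.
\begin{enumerate}
\item For $n\geq1$ we have $f(x_n)\leq\Phi(x_n,y_n)\leq\Phi(x_1,y_1)<+\infty$, so $(x_n)$ is bounded. The definition of $h^*$ gives
\[
\Phi(x,y)\geq g(x)+\norm{y}-\max_{\norm{v}\leq1}h(x+v),
\]
so $(y_n)$ is bounded too. The results quoted above now apply.

\item For critical pairs $(x,y)$ and $(\tilde x,\tilde y)$, the subgradient inequalities for $g$ and $h$ give
\[
\abs{f(\tilde x)-f(x)}\leq\inpr{\tilde y-y}{\tilde x-x}.
\]
Thus $(x,y)\mapsto f(x)$ has derivative zero along every $C^1$ curve of critical pairs. The set of critical pairs is definable, so it is a finite union of connected $C^1$ manifolds. Hence $f(x)$ takes only finitely many values on this set. Let $N$ be their number, and choose $\delta>0$ such that none of them lies in $(\min f,\min f+\delta)$. By lower semicontinuity and monotonicity,
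\[
f(\bar x)=\Phi(\bar x,\bar y)\leq\Phi(x_0,y_0)=f(x_0)<\min f+\delta.
\]
Therefore $f(\bar x)=\min f$.

\item The restarting pair satisfies $\Phi(\bar x,y)=f(\bar x)$ and is not critical. So the next run ends at a strictly smaller one of the $N$ critical values.\qedhere
\end{enumerate}
\end{proof}

Changing the subgradient of $h$ in order to leave a critical point is a classical idea \cite{TaoAn}. For other ways of reaching d-stationary points, see \cite{PRA,LHP,GreensteinHallak}.

\subsection{Lower semicontinuous objectives}

Constraints and discontinuous terms, such as the rank or the number of nonzero entries, can be handled by Clarke's exact penalization with the distance function \cite[Proposition 2.4.3]{Clarke}. Theorem \ref{thm:main} turns this penalization into a d.c.\ program, with no constraint qualification.

\begin{proposition}\label{prop:lsc}
Let $F:\RR^m\to\RR\cup\{+\infty\}$ be proper, lower semicontinuous and definable, and put
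\[
f(x,t):=t+2\dist\bigl((x,t),\epi F\bigr).
\]
\begin{enumerate}
\item The function $f$ is the difference of two elements of $\Kk_{m+1}$.
\item We have $\inf f=\inf F$, and the minimizers of $f$ are the pairs $(x,F(x))$ for which $x$ minimizes $F$. If $F$ is coercive, then so is $f$.
\item If $(x,t)$ is d-stationary for $f$, then $t=F(x)$, and $x$ is Fr\'echet stationary for $F$, i.e.,
\[
\liminf_{z\to x,\ z\neq x}\frac{F(z)-F(x)}{\norm{z-x}}\geq0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}
\item The function $f$ is Lipschitz and definable, so Theorem \ref{thm:main} applies.
\item Let $(\tilde x,\tilde t)$ be a point of $\epi F$ nearest to $(x,t)$, at distance $d$. Then
\[
f(x,t)\geq\tilde t+d\geq F(\tilde x)+d.
\]
Moreover, $f(x,t)=t$ on $\epi F$. This gives the statements on infima and minimizers. If $F$ is coercive, then it is bounded below, and an upper bound on $f(x,t)$ bounds $\tilde x$, $\tilde t$ and $d$.
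\item At a point outside $\epi F$, the derivative of $f$ in the unit direction towards a nearest point is at most $-1$. If $t>F(x)$, its derivative in the direction $(0,-1)$ is $-1$. Hence $t=F(x)$.

If the lower limit were negative, there would be $\sigma>0$ and points $z_j\to x$, $z_j\neq x$, with $(z_j,t-\sigma\norm{z_j-x})\in\epi F$. Along a subsequence, $(z_j-x)/\norm{z_j-x}$ converges to some $v$. Since $f$ is Lipschitz, this gives $f'((x,t);(v,-\sigma))=-\sigma<0$, a contradiction.\qedhere
\end{enumerate}
\end{proof}

By Theorem \ref{thm:algorithm} and Proposition \ref{prop:lsc}, every proper, coercive, lower semicontinuous and definable objective has a d.c.\ formulation on which finitely many runs of \eqref{eq:algorithm} produce a Fr\'echet stationary point.

\begin{remark}
These are existence results. They do not say that the proximal points of the components are cheap to compute, or that the inclusion $\partial h(\bar x)\subseteq\partial g(\bar x)$ is easy to test. We also leave open how $M(m,D)$ grows, and whether $h$ can be chosen of class $C^1$ when $f$ is Clarke regular. For such a decomposition, every critical pair would give a d-stationary point and no restart would be needed.
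\end{remark}

\begin{thebibliography}{99}

\bibitem{AhmadiHall} A.~A. Ahmadi and G. Hall, DC decomposition of nonconvex polynomials with algebraic techniques, \emph{Math. Program.} 169 (2018), 69--94.

\bibitem{Aleksandrov} A.~D. Aleksandrov, Surfaces represented by the difference of convex functions, \emph{Dokl. Akad. Nauk SSSR} 72 (1950), 613--616.

\bibitem{AttouchBolte} H. Attouch and J. Bolte, On the convergence of the proximal algorithm for nonsmooth functions involving analytic features, \emph{Math. Program.} 116 (2009), 5--16.

\bibitem{ABS} H. Attouch, J. Bolte and B.~F. Svaiter, Convergence of descent methods for semi-algebraic and tame problems, \emph{Math. Program.} 137 (2013), 91--129.

\bibitem{AwerbuchKleinberg} B. Awerbuch and R. Kleinberg, Online linear optimization and adaptive routing, \emph{J. Comput. System Sci.} 74 (2008), 97--114.

\bibitem{BacakBorwein} M. Ba\v{c}\'ak and J.~M. Borwein, On difference convexity of locally Lipschitz functions, \emph{Optimization} 60 (2011), 961--978.

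\bibitem{BFR} R. Baier, E. Farkhi and V. Roshchina, Directed subdifferentiable functions and the directed subdifferential without delta-convex structure, arXiv:1212.1508.

\bibitem{BanertBot} S. Banert and R.~I. Bo\c{t}, A general double-proximal gradient algorithm for d.c. programming, \emph{Math. Program.} 178 (2019), 301--326; arXiv:1610.06538.

\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{BDLS} J. Bolte, A. Daniilidis, A. Lewis and M. Shiota, Clarke subgradients of stratifiable functions, \emph{SIAM J. Optim.} 18 (2007), 556--572.

\bibitem{Clarke} F.~H. Clarke, \emph{Optimization and Nonsmooth Analysis}, Wiley, 1983.

\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{GreensteinHallak} D. Greenstein and N. Hallak, Achieving directional-stationarity from a single random direction step, arXiv:2605.22045.

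\bibitem{Hartman} P. Hartman, On functions representable as a difference of convex functions, \emph{Pacific J. Math.} 9 (1959), 707--713.

\bibitem{KongLewis} S. Kong and A.~S. Lewis, The cost of nonconvexity in deterministic nonsmooth optimization, arXiv:2210.00652.

\bibitem{Kurdyka} K. Kurdyka, On a subanalytic stratification satisfying a Whitney property with exponent 1, in: \emph{Real Algebraic Geometry (Rennes, 1991)}, Lecture Notes in Math. 1524, Springer, 1992, 316--322.

\bibitem{KurdykaPawlucki} K. Kurdyka and W. Paw\l ucki, Subanalytic version of Whitney's extension theorem, \emph{Studia Math.} 124 (1997), 269--280.

\bibitem{LHP} H.~A. Le Thi, V.~N. Huynh and T. Pham Dinh, Finding directional stationary points of DC programs, arXiv:2605.15838.

\bibitem{NPR} M. Nouiehed, J.-S. Pang and M. Razaviyayn, On the pervasiveness of difference-convexity in optimization and statistics, \emph{Math. Program.} 174 (2019), 195--222.

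\bibitem{PRA} J.-S. Pang, M. Razaviyayn and A. Alvarado, Computing B-stationary points of nonsmooth DC programs, \emph{Math. Oper. Res.} 42 (2017), 95--118.

\bibitem{Pawlucki} W. Paw\l ucki, Lipschitz cell decomposition in o-minimal structures I, \emph{Illinois J. Math.} 52 (2008), 1045--1063.

\bibitem{TaoAn} Pham Dinh Tao and Le Thi Hoai An, Convex analysis approach to d.c. programming: theory, algorithms and applications, \emph{Acta Math. Vietnam.} 22 (1997), 289--355.

\bibitem{PZ1} D. Pokorn\'y and L. Zaj\'i\v{c}ek, On sets in $\RR^d$ with DC distance function, arXiv:1904.12223.

\bibitem{PZ2} D. Pokorn\'y and L. Zaj\'i\v{c}ek, A characterization of sets in $\RR^2$ with DC distance function, arXiv:2006.04303.

\bibitem{VeselyZajicek} L. Vesel\'y and L. Zaj\'i\v{c}ek, Delta-convex mappings between Banach spaces and applications, \emph{Dissertationes Math.} 289 (1989).

\end{thebibliography}

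\end{document}
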